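# A short proof of half-delocalization for slowly damped eigenmodes on Anosov manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rivière proved that semiclassical measures of slowly damped eigenmodes on an Anosov manifold give positive weight to ergodic components of nearly half the Ruelle entropy bound or more. We give a short proof that uses semiclassical analysis only at fixed times. It needs neither the hyperbolic dispersion estimate nor Egorov's theorem at logarithmic times. Their place is taken by the three-lines theorem and a count of lattice paths. The proof also bounds the entropy of the whole measure. For Laplace eigenfunctions it gives the bound conjectured by Anantharaman and Nonnenmacher, in every dimension.

## 1. Introduction

Let $M$ be a compact Riemannian manifold without boundary, of dimension $d\ge2$. Let $g^t$ be the Hamiltonian flow of $p=\frac12(|\xi|^2-1)$ on $T^*M$, and assume that it is Anosov on $S^*M$. Put
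$$J_t(\rho)=\big|\det\big(d_\rho g^t|_{E^u(\rho)}\big)\big|.$$
For an invariant probability measure $\mu$ on $S^*M$, let $H(\mu)$ be its Kolmogorov–Sinai entropy, let $\mu=\int\mu_\rho\,d\mu(\rho)$ be its ergodic decomposition, and put
$$\Lambda(\mu)=\int\log J_1\,d\mu .$$
In the notation of [R12], $J^u=1/J_1$, so $\Lambda(\mu)=-\int\log J^u\,d\mu$.

A *semiclassical measure* of unit vectors $\psi_h\in L^2(M)$ is a limit, along a sequence $h\to0$, of the distributions $b\mapsto\langle \mathrm{Op}_h(b)\psi_h,\psi_h\rangle$, $b\in C_c^\infty(T^*M)$.

**Theorem 1** (Rivière [R12]). *Let $V\in C^\infty(M)$, $V\ge0$, and let $P_0>0$. There are $c(P_0),C(P_0)>0$ with the following property. Suppose that $\|\psi_h\|=1$ and*
$$\Big(-\tfrac{h^2}{2}\Delta-ih\sqrt{2z_h}\,V\Big)\psi_h=z_h\psi_h,\qquad |\operatorname{Re}z_h-\tfrac12|\le h,\qquad \operatorname{Im}z_h\ge-\frac{C(P_0)h}{|\log h|}.$$
*Then every semiclassical measure $\mu$ of $(\psi_h)$ satisfies*
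$$\mu\big\{\rho:\ H(\mu_\rho)\ge\tfrac12\Lambda(\mu_\rho)-P_0\big\}\ge c(P_0).$$

Here the square root has positive real part.

### Previous work

For $V=0$, Anantharaman [A] proved Theorem 1 with $\inf_\nu\Lambda(\nu)$ in place of $\Lambda(\mu_\rho)$. Rivière's proof, the only one I know, follows her strategy. It imports the hyperbolic dispersion estimate, which comes from a WKB analysis up to large multiples of $|\log h|$ (see also [AN, NZ, S]). It then transfers this estimate to bounded times. The transfer uses $h$-dependent quantum partitions, Egorov's theorem at logarithmic times, and submultiplicativity and subinvariance lemmas. The related results of [R14] use similar tools.

For Laplace eigenfunctions, Anantharaman and Nonnenmacher [AN] conjectured that
$$H(\mu)\ge\tfrac12\Lambda(\mu),\tag{1}$$
and proved this in constant curvature. With Koch [AKN] they proved $H(\mu)\ge\Lambda(\mu)-\frac{d-1}2\lambda_{\max}$, where $\lambda_{\max}$ is the maximal expansion rate. Rivière [R10] proved (1) for surfaces. Eswarathasan [E] extended the bound of [AKN] to states in spectral windows of width $\eta h/|\log h|$, with a loss $O(\eta)$.

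### What is new

We prove the following stronger statement by a different and shorter argument.

**Theorem 2.** *There is a constant $C_M>0$, depending only on $M$, with the following property. Let $(q_h)$ be bounded in $C^\infty(M;\mathbb C)$ with $\operatorname{Re}q_h\ge0$, and put*
$$P_h=\tfrac12(-h^2\Delta-1)-ihq_h .$$
*Let $0<\eta\le10^{-2}$, $\|\psi_h\|=1$ and $\|P_h\psi_h\|\le\eta h/|\log h|$. Then every semiclassical measure $\mu$ of $(\psi_h)$ is an invariant probability measure on $S^*M$, and*
$$H(\mu)\ge\tfrac12\Lambda(\mu)-C_M\eta^{1/3}.$$

Letting $\eta\to0$ gives the next statement. I know of no earlier proof of (1) for general Anosov manifolds with $d\ge3$.

**Corollary 3.** *If $\|P_h\psi_h\|=o(h/|\log h|)$, and in particular for Laplace eigenfunctions, then (1) holds.*

To prove Theorem 2, we write the propagator at a fixed large time $T$ as a matrix in a frame of wave packets. Its entries are at most $CJ_T^{-1/2}$ (§3). Powers of the matrix are sums over paths, which we bound by the triangle inequality and a count (§4). A matrix inequality (§2) turns this into information about $\mu$ (§5). That inequality holds for any contraction, which is why the Ehrenfest time plays no role.

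We use the following standard tools without proof:

- pseudodifferential calculus in the ordinary symbol classes [Z];
- the facts on Wigner functions and metaplectic operators stated in §3.2 [F];
- basic properties of entropy [W], including $H(\mu)=\int H(\mu_\rho)\,d\mu(\rho)$, and Ruelle's inequality $H\le\Lambda$ [Ru].

**Theorem 2 implies Theorem 1.** Take
$$C(P_0)=\eta=\min\big\{10^{-2},(P_0/2C_M)^3\big\}.$$
Pairing the eigenvalue equation with $\psi_h$ gives $\operatorname{Im}z_h=-h\operatorname{Re}\sqrt{2z_h}\,\langle V\psi_h,\psi_h\rangle\le0$. Hence $|\operatorname{Im}z_h|\le\eta h/|\log h|$. Put
$$q_h=\sqrt{2z_h}\,V-i(\operatorname{Re}z_h-\tfrac12)/h.$$
Then $P_h\psi_h=i(\operatorname{Im}z_h)\psi_h$, and Theorem 2 applies.

It follows that $G(\rho)=H(\mu_\rho)-\frac12\Lambda(\mu_\rho)$ has integral at least $-P_0/2$. By Ruelle's inequality $G\le\Lambda_0/2$, where $\Lambda_0=\max_{S^*M}\log J_1$. So $a=\mu\{G\ge-P_0\}$ satisfies $-P_0/2\le a\Lambda_0/2-(1-a)P_0$, that is,
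$$a\ge c(P_0):=\frac{P_0}{\Lambda_0+2P_0}.$$
Neither constant depends on $V$. ∎

**Conventions.** Constants $C,C_1,C_2$ depend only on $M$ and on choices made once for $M$. In particular, *they do not depend on $T$*. Constants in $O(\cdot)$, and the meaning of "small $h$", may depend on all fixed data, including $T$ and the family $(q_h)$. We write $\langle v\rangle=(1+|v|^2)^{1/2}$.

## 2. A matrix inequality

The next lemma is the main step. The interpolation idea is the one behind the multivariate Golden–Thompson inequality of Sutter, Berta and Tomamichel [SBT]. Interpolation also underlies the entropic uncertainty principle used in [AN].

**Lemma 4.** *Let $I$ be a finite set, $B$ a matrix on $\ell^2(I)$ with $\|B\|\le1$, and $u$ a unit vector. Let $w:I\to\mathbb R$ satisfy $\max w-\min w\le R$, where $R\ge1$. Suppose that $n\ge1$, $0<s\le\frac13$ and $n\|Bu-u\|\le s^2$. Then*
$$\sum_i w(i)|u_i|^2\le\frac1n\log\Sigma+8Rs,\qquad\text{where}\quad \Sigma=\sum_{i_0,\dots,i_n}\ \prod_{l=0}^{n-1}|B_{i_{l+1}i_l}|\,e^{w(i_l)}.$$

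*Proof.* View $w$ as a diagonal matrix. Adding a constant to $w$ changes both sides equally, so assume $\langle wu,u\rangle=0$. Then $\|w\|\le R$. The entire function
$$F(\zeta)=\langle(Be^{\zeta w})^nu,u\rangle$$
is bounded on the strip $0\le\operatorname{Re}\zeta\le1$. On $\operatorname{Re}\zeta=0$ we have $|F|\le1$. On $\operatorname{Re}\zeta=1$, expanding the product gives $|F|\le\Sigma$. By the three-lines theorem,
$$|F(t)|\le\Sigma^t\qquad(0<t<1).\tag{2}$$

For $0\le k\le n$ we have $\|B^ku-u\|\le s^2$, and therefore
$$\|B^{*k}u-u\|^2\le2-2\operatorname{Re}\langle u,B^ku\rangle\le2s^2.$$
So $|F(0)-1|\le s^2$. Since $\langle wu,u\rangle=0$, we also get
$$|F'(0)|=\Big|\sum_{k=0}^{n-1}\langle wB^ku,B^{*(n-k)}u\rangle\Big|\le nR(s^2+\sqrt2\,s)\le2nRs.$$
Leibniz's rule gives $|F^{(k)}(0)|\le(nR)^k$ for all $k$. At $t=s/(nR)$ the Taylor series therefore yields
$$|F(t)-1|\le s^2+2s^2+(e^s-1-s)\le4s^2<\tfrac12 .$$
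Thus $|F(t)|\ge e^{-8s^2}$, and (2) gives $\frac1n\log\Sigma\ge-8Rs$. ∎

## 3. The propagator as a matrix

Assume the hypotheses of Theorem 2, and restrict $h$ to a sequence that defines $\mu$.

Since $(-h^2\Delta-1)\psi_h=O(h)$, ellipticity gives
$$\mathrm{Op}_h(b)\psi_h=\psi_h+O(h)\quad\text{if }b\in C_c^\infty(T^*M)\text{ equals 1 near }S^*M.\tag{3}$$
So $\mu$ is a probability measure on $S^*M$. Next,
$$h\langle(\operatorname{Re}q_h)\psi_h,\psi_h\rangle=-\operatorname{Im}\langle P_h\psi_h,\psi_h\rangle=o(h),$$
so $(\operatorname{Re}q_h)\psi_h\to0$ in $L^2$. The selfadjoint part $P_h'$ of $P_h$ thus satisfies $P_h'\psi_h=o(h)$. For all $b\in C_c^\infty(T^*M)$ it follows that
$$\int\{p,b\}\,d\mu=\lim\tfrac ih\langle[P_h',\mathrm{Op}_h(b)]\psi_h,\psi_h\rangle=0.$$
Hence $\mu$ is invariant.

We work on $X=\{\frac12\le|\xi|\le2\}\cong S^*M\times[\frac12,2]$, with the product metric. There the flow is $(\sigma,r)\mapsto(g^{rt}\sigma,r)$. Let $E^{cs}$ be the sum of the stable, flow and radial directions. Then $TX=E^u\oplus E^{cs}$ is a continuous invariant splitting, $J_t$ is defined on $X$, and for some $\gamma>0$,
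$$\|dg^{-t}|_{E^u}\|\le Ce^{-\gamma t},\qquad\|dg^t|_{E^{cs}}\|\le Ct\qquad(t\ge1).\tag{4}$$

Fix an integer $T\ge1$, and put $f=g^T$ and $U=e^{-iTP_h/h}$. Since $\operatorname{Re}q_h\ge0$, the operators $e^{-itP_h/h}$, $t\ge0$, are contractions. Hence
$$\|U\|\le1,\qquad\|U\psi_h-\psi_h\|\le T\eta/|\log h|.\tag{5}$$

### 3.1. A frame of wave packets

We use the Fourier-series frames of [DGM]. For $\rho=(x_0,\xi_0)\in\mathbb R^{2d}$ and a *profile* $a$ in the Schwartz space $\mathcal S(\mathbb R^d)$, put
$$\Phi_\rho a(x)=h^{-d/4}e^{i\xi_0\cdot(x-x_0)/h}\,a\big((x-x_0)/\sqrt h\big).$$
Fix a real $\theta\in C_c^\infty((-1,1)^d)$ with $\sum_{m\in\mathbb Z^d}\theta(y-m)^2=(2\pi)^{-d}$.

Fix finitely many charts $\kappa$ covering $M$ in which the Riemannian volume is Lebesgue measure. (To obtain one, replace $x_1$ by a primitive in $x_1$ of the volume density.) Choose real smooth $\chi_\kappa$, compactly supported in these charts, with $\sum\chi_\kappa^2=1$. Let $K_\kappa$ be a compact neighbourhood of $\operatorname{supp}\chi_\kappa$ in the chart. A packet $\Phi_\rho a$ centred over $K_\kappa$ is regarded as a function on $M$ by means of a fixed cutoff equal to 1 near $K_\kappa$. This changes it by $O(h^\infty)$, and we omit the cutoff from the notation.

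An *index* is a pair $j=(\kappa_j,\rho_j)$, with $\rho_j\in\sqrt h\,\mathbb Z^{2d}$, such that
$$e_j=\chi_{\kappa_j}\Phi_{\rho_j}\theta$$
is nonzero. We also regard $\rho_j$ as a point of $T^*M$. Put $\Gamma\phi=(\langle\phi,e_j\rangle)_j$.

**Lemma 5.** *The map $\Gamma:L^2(M)\to\ell^2$ is an isometry. For $b\in C_c^\infty(T^*M)$, uniformly over unit vectors $\phi$,*
$$\sum_jb(\rho_j)|\langle\phi,e_j\rangle|^2=\langle\mathrm{Op}_h(b)\phi,\phi\rangle+O(\sqrt h).$$

*Proof.* On $\mathbb R^d$ put $\Gamma_a\phi=(\langle\phi,\Phi_\rho a\rangle)_{\rho\in\sqrt h\mathbb Z^{2d}}$. If $\operatorname{supp}a\subset(-2,2)^d$, Parseval's identity for Fourier series gives
$$\|\Gamma_a\phi\|^2=(2\pi)^d\int|\phi(x)|^2\sum_{m\in\mathbb Z^d}|a(x/\sqrt h-m)|^2\,dx.$$
So $\Gamma_\theta$ and $\Gamma$ are isometries, and $\|\Gamma_a\|\le C\sup|a|$.

For a real linear form $\omega$ on $\mathbb R^{2d}$,
$$e^{-i\omega(x,hD)}\Phi_\rho\theta=e^{-i\omega(\rho)}\Phi_\rho\theta_\omega,\qquad\theta_\omega=e^{-i\sqrt h\,\omega(y,D_y)}\theta.$$
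If $\sqrt h|\omega|\le1$, then $\theta_\omega-\theta$ is supported in $(-2,2)^d$ and bounded by $C\sqrt h|\omega|$. Hence
$$\|\Gamma_\theta e^{i\omega(x,hD)}-e^{i\omega}\Gamma_\theta\|\le C\sqrt h|\omega|.$$
This is also true when $\sqrt h|\omega|>1$, since the left side is at most 2. Fourier inversion now gives $\Gamma_\theta\mathrm{Op}_h^w(b)=b\,\Gamma_\theta+O(\sqrt h)$ for $b\in C_c^\infty(\mathbb R^{2d})$. Apply this to $\chi_\kappa\phi$ in each chart, with $b$ cut off outside a neighbourhood of $K_\kappa$, and sum over $\kappa$. ∎

Let $I=\{j:\rho_j\in X\}$, so that $\#I\le Ch^{-d}$. Let $u$ be the restriction of $\Gamma\psi_h$ to $I$, normalized to have norm 1. By Lemma 5 and (3),
$$\|u-\Gamma\psi_h\|=O(h^{1/4}),\qquad\sum_{j\in I}|u_j|^2\delta_{\rho_j}\rightharpoonup\mu.\tag{6}$$

### 3.2. Propagation for a fixed time

We recall some facts from [F]. The Wigner function $W_a\in\mathcal S(\mathbb R^{2d})$ stays in a bounded set when $a\in\mathcal S(\mathbb R^d)$ does. Moyal's identity reads
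$$|\langle\Phi_\rho a,\Phi_{\rho+\sqrt hv}\,a'\rangle|^2=(2\pi)^d\int W_a(Y)W_{a'}(Y-v)\,dY.\tag{7}$$
A symplectic matrix $A$ has a unitary metaplectic operator $\widehat A$, defined up to a phase. It acts continuously on $\mathcal S$, locally uniformly in $A$, and $W_{\widehat Aa}=W_a\circ A^{-1}$. The propagator of a real quadratic Weyl Hamiltonian is the metaplectic operator of its classical flow.

The next lemma is the classical propagation of wave packets [CR, PU]. It does not use hyperbolicity. We include the proof to cover the damping term.

**Lemma 6.** *Fix $N$. Let $i\in I$, and suppose that $f\rho_i$ lies over $K_\kappa$. Let $A$ be the matrix of $df(\rho_i)$ from the chart $\kappa_i$ to the chart $\kappa$. Then, in the chart $\kappa$ and uniformly in $i$,*
$$Ue_i=\Phi_{f\rho_i}\big(c\,\widehat A\theta+O_{\mathcal S}(\sqrt h)\big)+O_{L^2(M)}(h^N),\qquad|c|\le1.$$

*Proof.* The profile of $e_i$ is $\chi_{\kappa_i}(x_i)\theta+O_{\mathcal S}(\sqrt h)$, where $x_i$ is the base point of $\rho_i$. Cut the orbit $\rho(t)=(x(t),\xi(t))$ of $\rho_i$, $0\le t\le T$, into $O(1)$ arcs, each lying over a single set $K_{\kappa'}$.

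On one arc, look for a solution of $ih\partial_t\phi=P_h\phi$ of the form $e^{i\sigma(t)/h}\Phi_{\rho(t)}a(t)$, with $\dot\sigma=\xi\cdot\dot x-p$. In our charts $P_h$ has Weyl symbol $p-ihq_h+O(h^2)$. Taylor expand it at $\rho(t)$. The terms of order $1$ and $\sqrt h$ cancel, by the choice of $\sigma$ and Hamilton's equations. What remains is
$$i\partial_ta=\big(Q_0(t)-iq_h(x(t))+h^{1/2}Q_1(t)+hQ_2(t)+\cdots\big)a.$$
Here $Q_0(t)$ is the Weyl quantization of the quadratic Taylor term of $p$ at $\rho(t)$. The other $Q_k(t)$ are differential operators with polynomial coefficients, uniformly bounded in $h$ as operators on $\mathcal S$.

The propagator of $Q_0-iq_h(x(t))$ is the metaplectic operator of the linearized flow, times the scalar $\exp(-\int q_h(x(t))\,dt)$, which has modulus at most 1. So we can solve in $\mathcal S$, order by order in $\sqrt h$. After finitely many orders the error in the equation for $\phi$ is $O_{L^2}(h^{N+1})$. By Duhamel's formula and contractivity, the error in the solution is $O_{L^2}(h^N)$.

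Between arcs, and at the two ends, we change charts by a volume-preserving map $x=\Psi(x')$. By Taylor's formula this replaces a profile $a$ by
$$e^{i\xi\cdot\Psi''(y,y)/2}\,a(\Psi'y)+O_{\mathcal S}(\sqrt h),$$
with the derivatives taken at the centre of the packet. The leading term is the metaplectic operator of the linearized change of phase-space coordinates. Composing these $O(1)$ steps proves the lemma. ∎

### 3.3. The matrix entries

For $i,j\in I$, write $i\to j$ if $\operatorname{dist}(f\rho_i,\rho_j)\le h^{1/4}$. In that case let $A$ be the matrix of $df(\rho_i)$ from $\kappa_i$ to $\kappa_j$. In the chart $\kappa_j$ write
$$\rho_j=f\rho_i+\sqrt h\,(AY_{ij}+Z_{ij}),\tag{8}$$
choosing $(Y_{ij},Z_{ij})\in\mathbb R^{4d}$ of least Euclidean norm. This norm $r$ satisfies
$$r\le|v|\le Ch^{-1/4},\qquad\text{where } v=(\rho_j-f\rho_i)/\sqrt h.\tag{9}$$
One can think of $Y_{ij}$ and $Z_{ij}$ as jumps made before and after applying $f$. The *label* $\ell_{ij}\in\mathbb Z^{4d}$ is the coordinatewise integer part of $(Y_{ij},Z_{ij})$.

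**Lemma 7.** *If $i\not\to j$, then $\langle Ue_i,e_j\rangle=O(h^\infty)$, uniformly in $i,j\in I$. For small $h$ and all $i\to j$,*
$$|\langle Ue_i,e_j\rangle|\le C\,J_T(\rho_i)^{-1/2}\langle\ell_{ij}\rangle^{-4d-1}.$$

*Proof.* If $f\rho_i$ does not lie over $K_{\kappa_j}$, Lemma 6 in another chart shows that $Ue_i$ is $O_{L^2}(h^\infty)$ on $\operatorname{supp}e_j$. Otherwise $A$ and $v$ are defined, and Lemma 6 and (7) give, for every $N$,
$$|\langle Ue_i,e_j\rangle|\le C\Big(\int|W_\theta(Y)\,W_\theta(AY-v)|\,dY\Big)^{1/2}+O(\sqrt h\langle v\rangle^{-N})+O(h^N).\tag{10}$$
If $i\not\to j$, then $|v|\ge h^{-1/4}/C$, and the first claim follows.

Now let $i\to j$ and take $N=4d+1$. By minimality of $r$, we have $\langle Y\rangle\langle AY-v\rangle\ge\langle r\rangle$ for every $Y$. Since $W_\theta$ is a fixed Schwartz function, the integral in (10) is at most
$$C\langle r\rangle^{-2N}\int\langle Y\rangle^{-3d}\langle AY-v\rangle^{-3d}\,dY.$$
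Decompose $Y=Y^u+Y^\perp$ orthogonally, with $Y^u\in E^u(\rho_i)$, and use $\langle Y\rangle\ge\langle Y^\perp\rangle$. The change of variable $Y^u\mapsto AY^u$ gives
$$\int_{E^u}\langle AY^u+AY^\perp-v\rangle^{-3d}\,dY^u\le C/J_T(\rho_i).$$
Integrating in $Y^\perp$, we find that the first term of (10) is at most $CJ_T(\rho_i)^{-1/2}\langle r\rangle^{-N}$. By (9), and because $T$ is fixed, the other two terms obey the same bound for small $h$. ∎

Define a matrix $S$ on $\ell^2(I)$ by
$$S_{ji}=\begin{cases}(1+h)^{-1}\langle Ue_i,e_j\rangle&\text{if }i\to j,\\0&\text{otherwise.}\end{cases}$$
The full matrix $(\langle Ue_i,e_j\rangle)_{j,i\in I}$ is the compression to $\ell^2(I)$ of the contraction $\Gamma U\Gamma^*$. The discarded entries form a matrix of norm $O(h^\infty)$. So (5) and (6) give, for small $h$,
$$\|S\|\le1,\qquad\|Su-u\|\le2T\eta/|\log h|.\tag{11}$$

## 4. Counting paths

A *path* of length $N$ is a sequence $j_0\to j_1\to\dots\to j_N$. Given $\delta>0$, we say that it *follows* $y=(y_0,\dots,y_{N-1})\in X^N$ if $\operatorname{dist}(\rho_{j_k},y_k)\le3\delta$ for all $k<N$. The next lemma takes the place of the hyperbolic dispersion estimate.

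**Lemma 8.** *For every sufficiently large $T$ there are $\delta\in(0,1)$ and $h_0>0$ such that, for all $h<h_0$, all $N\ge1$ and all $y\in X^N$,*
$$\sum_{\text{paths following }y}\ \prod_{k=0}^{N-1}|S_{j_{k+1}j_k}|\,J_T(\rho_{j_k})^{1/2}\le(\#I)^2\,(CT^{2d})^N.$$

*Proof.* The *code* of a path consists of its endpoints $j_0,j_N$, its charts $\kappa_{j_k}$ and its labels $\ell_k=\ell_{j_kj_{k+1}}$. By Lemma 7, a path contributes at most $\prod_kC\langle\ell_k\rangle^{-4d-1}$. The sum of this quantity over all codes is at most $(\#I)^2C^N$. It therefore suffices to show that at most $(CT^{2d})^N$ paths following $y$ share a given code.

Take two such paths, with points $\rho_k$ and $\rho_k'$. In their common charts put
$$\tau_k=(\rho_k'-\rho_k)/\sqrt h\in\mathbb Z^{2d},\qquad D_k=1+|\tau_k|.$$
Subtracting the two instances of (8) gives, for $0\le k<N$,
$$\tau_{k+1}=\frac{f\rho_k'-f\rho_k}{\sqrt h}+A_k(Y_k'-Y_k)+(A_k'-A_k)Y_k'+(Z_k'-Z_k).$$
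We estimate these terms, writing $C_T$ for constants that depend only on $M$ and $T$.

- Since $\operatorname{dist}(\rho_k,\rho_k')\le6\delta$, the first term differs from $A_k\tau_k$ by at most $C_T\delta|\tau_k|$ when $\delta$ is small.
- Since the labels agree, $|Y_k'-Y_k|$ and $|Z_k'-Z_k|$ are at most $\sqrt{2d}$.
- Since $\|A_k'-A_k\|\le C_T\sqrt h|\tau_k|$, (9) bounds the third term by $C_Th^{1/4}|\tau_k|$.

So, for $\delta$ and $h$ small in terms of $T$,
$$\tau_{k+1}=A_k(\tau_k+\alpha_k)+\beta_k,\qquad|\alpha_k|\le C,\quad|\beta_k|\le CD_k.$$

Let $\pi_k$ be either of the projections $\pi_k^u,\pi_k^{cs}$ of the splitting at $\rho_k$. The splitting is invariant and uniformly continuous, and $\rho_{k+1}$ is within $h^{1/4}$ of $f\rho_k$. Hence $\|\pi_{k+1}A_k-A_k\pi_k\|\le1$ for small $h$, and so
$$|\pi_{k+1}\tau_{k+1}-A_k\pi_k(\tau_k+\alpha_k)|\le CD_k.$$
By (4), this implies
$$|\pi^{cs}_{k+1}\tau_{k+1}|\le CTD_k,\qquad|\pi_k^u\tau_k|\le C+Ce^{-\gamma T}(D_k+D_{k+1}).$$
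Adding the bounds for the two components of $\tau_k$, we obtain a constant $C_1\ge1$ such that
$$D_k\le C_1TD_{k-1}+C_1e^{-\gamma T}(D_k+D_{k+1})\qquad(0<k<N).\tag{12}$$

Take $T$ so large that $C_1e^{-\gamma T}(1+2C_1T)\le\frac12$. We claim that
$$D_k\le2C_1TD_{k-1}\qquad(1\le k\le N).$$
This holds for $k=N$, because the endpoints agree and so $D_N=1$. If it holds for $k+1$, then (12) gives $D_k\le C_1TD_{k-1}+\frac12D_k$, so it holds for $k$.

In particular, if the two paths agree at step $k-1$, then the lattice vector $\tau_k$ has length at most $2C_1T$. Thus, among paths following $y$ with a given code, each initial segment has at most $(4C_1T+1)^{2d}$ possible next indices. This is the required count. All smallness conditions concerned a single step, so they are independent of $N$ and $y$. ∎

## 5. Proof of Theorem 2

Fix $T$ and $\delta$ as in Lemma 8, and an integer $L\ge1+|\log\delta|$. We will let $h\to0$, then $L\to\infty$, then $T\to\infty$.

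**The weight.** Let $\nu$ be the average of $\mu$ and the normalized volume of $X$. Put
$$d_L(\rho,\sigma)=\max_{0\le k<L}\operatorname{dist}(f^k\rho,f^k\sigma).$$
Choose a continuous function $\vartheta$ on $[0,\infty)$ with $1_{[0,\delta]}\le\vartheta\le1_{[0,2\delta]}$, and define on $X$
$$m(\rho)=\int\vartheta(d_L(\rho,\sigma))\,d\nu(\sigma),\qquad w=\log m+\tfrac12\log J_{LT}.$$
Since $g^t$ is $e^{Ct}$-Lipschitz on $X$, the volume part of $\nu$ gives $C^{-1}(\delta e^{-CLT})^{2d}\le m\le1$. So $w$ is continuous, and for some $C_2\ge1$,
$$\max w-\min w\le R:=C_2LT.$$

**Lower bound for $\int w\,d\mu$.** Let $\mathcal Q$ be a finite Borel partition of $S^*M$ into sets of diameter at most $\delta$, and put $\mathcal Q_L=\bigvee_{k=0}^{L-1}f^{-k}\mathcal Q$. If $\rho\in Q\in\mathcal Q_L$, then $m(\rho)\ge\frac12\mu(Q)$. Hence
$$\int w\,d\mu\ge\tfrac12LT\Lambda(\mu)+\sum_{Q\in\mathcal Q_L}\mu(Q)\log\mu(Q)-\log2.$$
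The entropy of $f=g^T$ is $TH(\mu)$. So, by the definition of entropy,
$$\liminf_{L\to\infty}\frac1{LT}\int w\,d\mu\ge\tfrac12\Lambda(\mu)-H(\mu).\tag{13}$$

**Upper bound for $\int w\,d\mu$.** Apply Lemma 4 to $B=S^L$, the vector $u$ and the function $j\mapsto w(\rho_j)$, with
$$n=\Big\lfloor\frac{\eta^{-1/3}|\log h|}{LT}\Big\rfloor,\qquad s=\sqrt2\,\eta^{1/3}\le\tfrac13.$$
Its hypotheses hold for small $h$, because (11) gives $n\|Bu-u\|\le2nLT\eta/|\log h|\le s^2$. Expanding the entries of $S^L$ gives
$$\Sigma\le\sum_{\text{paths of length }nL}\ \prod_{k=0}^{nL-1}|S_{j_{k+1}j_k}|\ \prod_{l=0}^{n-1}e^{w(\rho_{j_{lL}})}.$$

Along any path, $\operatorname{dist}(\rho_{j_{lL+k}},f^k\rho_{j_{lL}})=O(h^{1/4})$ for $0\le k<L$, with a constant depending only on $M$, $T$ and $L$. Also $J_{LT}=\prod_{k<L}J_T\circ f^k$, and $\log J_T$ is uniformly continuous. So for small $h$,
$$e^{w(\rho_{j_{lL}})}\le2\prod_{k=0}^{L-1}J_T(\rho_{j_{lL+k}})^{1/2}\cdot\nu\big\{\sigma:\operatorname{dist}(\rho_{j_{lL+k}},f^k\sigma)\le3\delta\text{ for }0\le k<L\big\}.$$
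The product over $l$ of the last factors is the $\nu^{\otimes n}$-measure of those $(\sigma_0,\dots,\sigma_{n-1})$ for which the path follows the sequence $y_{lL+k}=f^k\sigma_l$. Exchange the sum over paths with the integral over $(\sigma_l)$, and apply Lemma 8. Since $\nu$ is a probability measure,
$$\Sigma\le2^n(\#I)^2(CT^{2d})^{nL}.$$

Lemma 4 now gives
$$\sum_{j\in I}w(\rho_j)|u_j|^2\le\log2+\frac{2\log\#I}{n}+L\log(CT^{2d})+8\sqrt2\,C_2LT\eta^{1/3}.$$
Let $h\to0$, using (6) and $\#I\le Ch^{-d}$, and divide by $LT$:
$$\frac1{LT}\int w\,d\mu\le\frac{\log2}{LT}+\frac{\log(CT^{2d})}{T}+(2d+8\sqrt2\,C_2)\,\eta^{1/3}.\tag{14}$$

**Conclusion.** Let $L\to\infty$ in (14) and use (13). Then let $T\to\infty$. Since $C$ and $C_2$ do not depend on $T$,
$$\tfrac12\Lambda(\mu)-H(\mu)\le(2d+8\sqrt2\,C_2)\,\eta^{1/3}.$$
This proves Theorem 2, and with it Theorem 1 and Corollary 3. ∎
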